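\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\nr}[1]{\left\Vert #1\right\Vert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\MS}{MS}
\DeclareMathOperator{\dev}{dev}

\begin{document}

\title[Subexponential resolvent estimates in polygonal domains]{Subexponential resolvent estimates for the Helmholtz equation in arbitrary polygonal domains}
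\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the high frequency Helmholtz equation outside a polygonal obstacle in the plane, with no assumption on the trapped trajectories. We prove that the cut-off resolvent is $O(e^{\e/h})$ for every $\e>0$, uniformly with respect to an absorption index which may vanish or be very slightly negative. Thus exponential trapping, which does occur for smooth obstacles, never occurs for a polygon. This follows from a unique continuation estimate with the same constant, valid from any open subset of any polygon or compact flat surface with conical points. The proof uses the diffraction by the vertices in place of a dynamical hypothesis.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

This paper is about the size, as $h$ goes to $0$, of the solution of the Helmholtz equation
\begin{equation}\label{helmholtz}
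(H_h-E)u=f,\qquad\text{where}\qquad H_h=-h^2\Delta-ihV_2(x).
\end{equation}
Here $E>0$ is a fixed energy, $f$ is a source and the real function $V_2$ is the absorption index. The equation is posed in a \emph{polygonal domain}, that is a connected open set $\Omega\subset\R^2$ whose boundary consists of finitely many disjoint simple closed polygonal lines. Each side carries either the Dirichlet or the Neumann condition, and $\Delta$ is the self-adjoint operator defined by the corresponding quadratic form. When $\Omega$ is unbounded we look for outgoing solutions, which satisfy the Sommerfeld radiation condition.

Resolvent estimates usually rest on an assumption about the classical flow. For Schr\"odinger operators on $\R^n$ the weighted resolvent is $O(1/h)$ if no trajectory is trapped \cite{RT}. J. Royer \cite{Roy} proved the same bound when the trapped trajectories are damped on average, even if $V_2$ changes sign. Polynomial bounds are known for several classes of hyperbolic trapped sets \cite{Ika,NZ,Vac}. Without any assumption, N. Burq \cite{Bur98} proved for smooth obstacles a bound of size $e^{C/h}$. This cannot be improved in general, since a cavity bounded by an arc of an ellipse already produces exponential growth \cite{BCGLL}.

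For polygons the trapped trajectories may accumulate on the vertices, where waves are diffracted, and the billiard flow is poorly understood when the angles are irrational. D. Baskin and J. Wunsch \cite{BW} obtained the bound $O(1/h)$ for non-trapping polygons with no three collinear vertices. S. Chandler-Wilde, E. Spence, A. Gibbs and V. Smyshlyaev \cite{CSGS} proved a polynomial bound for a class of trapping obstacles which contains two aligned squares. For general obstacles a polynomial bound holds outside a small set of frequencies \cite{LSW}. As far as we know, nothing better than an exponential bound was available for a general polygon and for all frequencies.

We prove that a polygon never traps exponentially, whatever its shape and its angles. We denote by $B_R$ the open disc of radius $R$ centered at the origin.

\begin{theorem}\label{th-res}
Let $\Omega$ be an unbounded polygonal domain with $\partial\Omega\subset B_R$, and let $E,m,\e>0$. There exists $h_0>0$ such that the following holds for $h\in\,]0,h_0]$. Let $f\in L^2(\Omega)$ and $V_2\in L^\infty(\Omega)$ vanish outside $B_R$, with
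\[
-e^{-\e/h}\leq V_2\leq m .
\]
Then \eqref{helmholtz} has a unique outgoing solution $u$, and
\[
\nr u_{L^2(\Omega\cap B_R)}\leq e^{\e/h}\nr f_{L^2(\Omega)} .
\]
\end{theorem}

The main case is $V_2=0$. The theorem applies for instance to any polygonal approximation of an elliptic cavity, however fine. It has the following consequence for the resonances, that is the poles $\kappa$ of the continuation of $(-\Delta-\kappa^2)^{-1}$ across the positive real axis.

\begin{corollary}\label{cor-res}
Let $\Omega$ be an unbounded polygonal domain and $\e>0$. For $k$ large enough there is no resonance $k-i\gamma$ with $0\leq\gamma\leq e^{-\e k}$.
\end{corollary}

Theorem \ref{th-res} comes from a unique continuation estimate. We state it also for flat surfaces, by which we mean compact connected oriented surfaces which are Euclidean outside finitely many conical points (see Section \ref{sec-dyn}).

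\begin{theorem}\label{th-uc}
Let $M$ be a bounded polygonal domain or a flat surface, let $\omega\subset M$ be open and non-empty, and let $\e>0$. There exists $h_0>0$ such that for $h\in\,]0,h_0]$ and $u$ in the domain of $\Delta$ we have
\[
\nr u_{L^2(M)}\leq e^{\e/h}\Big(\nr u_{L^2(\omega)}+\nr{(-h^2\Delta-1)u}_{L^2(M)}\Big).
\]
\end{theorem}

This is false in a disc or on a sphere, where the constant $e^{C/h}$ given by Carleman estimates is optimal. Lower bounds for the eigenfunctions of a polygon were proved by A. Hassell, L. Hillairet and J. Marzuola \cite{HHM} when $\omega$ is a neighborhood of all the vertices (see also \cite{BZ,CGM}), and by J. Marklof and Z. Rudnick \cite{MR} along a subsequence of density one when the polygon is rational. Their bounds are uniform in the eigenvalue. Ours is weaker, but it holds for every polygon, every open set and every eigenfunction. It also shows that the logarithmic decay rate of G. Lebeau \cite{Leb} for damped waves is never sharp in a polygon.

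\begin{corollary}\label{cor-bounded}
Let $\Omega$ be a bounded polygonal domain and let $\omega\subset\Omega$ be open and non-empty.
\begin{enumerate}[(i)]
\item If $-\Delta\varphi=\lambda^2\varphi$ and $\nr\varphi_{L^2(\Omega)}=1$, then $\nr\varphi_{L^2(\omega)}\geq e^{-o(\lambda)}$ as $\lambda\to+\infty$.
\item Let $a\in L^\infty(\Omega)$ be non-negative and bounded below by a positive constant on $\omega$. There is a function $\delta$ going to $0$ at infinity such that the solutions of $\partial_t^2u-\Delta u+a\partial_tu=0$ with Dirichlet condition satisfy, for $t\geq0$,
\[
\nr{\nabla u(t)}_{L^2}+\nr{\partial_tu(t)}_{L^2}\leq\frac{\delta(t)}{\ln(2+t)}\Big(\nr{\Delta u(0)}_{L^2}+\nr{\nabla\partial_tu(0)}_{L^2}\Big).
\]
\end{enumerate}
\end{corollary}

We do not reach a polynomial bound, which is what one would expect. Our argument gives no explicit rate, and it is restricted to dimension two.

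As in \cite{Roy}, the proof is a contradiction argument in the spirit of \cite{Leb,Bur02}: a sequence which violates Theorem \ref{th-uc} is shown to have a semiclassical measure which is at the same time zero and non-zero. Propagation along trajectories is not enough here, since many of them never meet $\omega$. The new point is a dichotomy for the set $Z$ where the sequence is not exponentially small in phase space. At each vertex, either all the rays leaving the vertex belong to $Z$, or the vertex does not diffract at all and the sequence is, near this vertex, a smooth solution in the plane. A recurrence argument excludes the first alternative. Once no vertex diffracts, the support of the measure is invariant under translations across the trajectories, so it must be empty.

Some ingredients are classical. The relation between incoming and outgoing waves on a cone goes back to Sommerfeld and to J. Cheeger and M. Taylor \cite{CT}. The proof of Proposition \ref{prop-pencil} is a version, averaged over the directions, of the argument of M. Keane \cite{Kea} for interval exchanges. Almost parallel returns of a trajectory were used by G. Galperin, T. Kr\"uger and S. Troubetzkoy \cite{GKT} for trajectories which stay away from the vertices. The Fourier analysis along a periodic trajectory is that of \cite{BZ,HHM}.

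Throughout the paper we set $P_h=-h^2\Delta-1$. A quantity is \emph{negligible} if it is $O(e^{-c/h})$ for some $c>0$. For a function this refers to the $L^2$ norm, unless otherwise stated.

Section \ref{sec-dyn} contains the results about the classical flow. In Section \ref{sec-vertex} we study the diffraction by a vertex. Theorem \ref{th-uc} is proved in Section \ref{sec-measure}, and the other statements in Section \ref{sec-res}. Two estimates for Bessel functions are given in the appendix.

\section{Classical dynamics on a flat surface}\label{sec-dyn}

A flat surface is a compact connected oriented surface $M$, with a finite set $\Sigma$ of vertices and a flat metric on $M_0=M\setminus\Sigma$, such that the following holds for some $r_0>0$. The balls $B(v,r_0)$, $v\in\Sigma$, are disjoint, and in each of them the metric reads $dr^2+r^2d\theta^2$ in positively oriented coordinates $0<r<r_0$, $\theta\in\R/\alpha_v\Z$. The angles $\alpha_v>0$ are arbitrary. We regard functions and sets near $v$ as periodic in $\theta\in\R$, and we use the local isometry
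\[
\dev:(r,\theta)\in\,]0,r_0[\,\times\R\longmapsto(r\cos\theta,r\sin\theta)\in\R^2 .
\]
The Laplacian on $M$ is the self-adjoint operator with form domain $H^1(M)$.

Let $SM_0$ be the unit tangent bundle, identified with the unit cotangent bundle. Its Liouville measure is finite. We denote by $\phi^t$ the geodesic flow, by $R^\delta$ the rotation of angle $\delta$ in the fibers, and we set $\tau^y=R^{-\pi/2}\phi^yR^{\pi/2}$. In a Euclidean chart,
\[
\phi^t(x,e)=(x+te,e),\qquad\tau^y(x,e)=(x+ye^\perp,e).
\]
These two flows are defined until a vertex is reached. A point $w\in SM_0$ is \emph{regular} if $\phi^tw$ is defined for all $t\in\R$.

\begin{definition}
A set $Z\subset SM_0$ is \emph{admissible} if it is closed and invariant under $R^\pi$ and under $\phi^t$, as long as the latter is defined. Let $Z$ be admissible and $v\in\Sigma$.
\begin{enumerate}[(i)]
\item A direction $\theta$ at $v$ is \emph{free} if the radial vectors at the points $(r,\theta)$, $0<r<r_0$, are not in $Z$. The free directions form an open set.
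\item The vertex $v$ is \emph{full} if it has no free direction.
\item The vertex $v$ is \emph{transparent} if, over $\{0<r<r_v\}$ for some $r_v\in\,]0,r_0]$, the set $Z$ is the inverse image by $\dev$ of a closed subset of $SB_{r_v}$ which is a union of oriented chords of the disc $B_{r_v}$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop-pencil}
Let $Z$ be admissible. A vertex which is not full has two free directions which differ by $\pi$.
\end{proposition}

\begin{proof}
{\bf 1.} Let $I$ be a compact interval of free directions at $v$, of positive length, and assume that no direction in $I-\pi$ is free. Only countably many geodesics join two vertices. Removing their directions from $I-\pi$, we get a set $J$ of positive measure such that for $\theta\in J$ the trajectory $\gamma_\theta(t)$ leaving $v$ in the direction $\theta$ is defined for all $t>0$ and lies in $Z$.

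For small $t,y>0$, the backward trajectory of $\tau^y\gamma_\theta(t)$ runs in the sector of angles $]\theta,\theta+\pi[$, at distance $y$ from the ray of direction $\theta+\pi\in I$. Since $Z$ is closed, there exists $\eta_0\in\,]0,r_0/2[$ such that $\tau^y\gamma_\theta(t)\notin Z$ for $\theta\in J$ and $t,y\in\,]0,\eta_0[$.

Let $\eta\in\,]0,\eta_0[$. Let $T(\theta)\in[\eta_0,+\infty]$ be the first time $t>0$ at which the segment $\{\tau^y\gamma_\theta(t),\ 0<y<\eta\}$ meets a vertex. By invariance of $Z$ we have
\begin{equation}\label{darkstrip}
\tau^y\gamma_\theta(t)\notin Z\qquad\text{for }0<t<T(\theta),\ 0<y<\eta .
\end{equation}

\noindent{\bf 2.} Let $J_\infty=\{\theta\in J: T(\theta)=+\infty\}$. The map $(\theta,t,y)\mapsto w=\tau^y\gamma_\theta(t)$ is injective on $J_\infty\times\,]0,+\infty[\,\times\,]0,\eta[$. Indeed, by \eqref{darkstrip}, $y$ is the least positive number such that $\tau^{-y}w\in Z$, and we recover $t$ and $\theta$ by following this point backward to $v$. This map sends $d\theta\,dt\,dy$ to the Liouville measure, which is finite. Hence $J_\infty$ has measure zero.

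\noindent{\bf 3.} For a vertex $v'$ and a direction $\theta'$ at $v'$, let $d(v',\theta')$ be the infimum of the $s\in\,]0,r_0[$ such that the unit vector at $(s,\theta')$ pointing along $\partial_\theta$ belongs to $Z$. We set $d(v',\theta')=r_0$ if there is no such $s$.

Let $\theta\in J\setminus J_\infty$. At time $T(\theta)$ the segment first meets a vertex $v'$ for some $y\in\,]0,\eta[$. Let $\theta'$ be the direction at $v'$ which points back along the segment. By \eqref{darkstrip} and invariance of $Z$ we have $d(v',\theta')=y$. Thus $(v',\theta')$ determines $\gamma_\theta(T(\theta))$, and the map $\theta\mapsto(v',\theta')$ is injective.

Developing in the plane the path which follows $\gamma_\theta$ and then turns left, we see that the triples $(\theta,t,y)$ for which this path ends at a vertex form countably many arcs, along each of which $v'$ and $\theta'-\theta$ are constant. So our injective map preserves the Lebesgue measure, and
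\[
|J|\leq\sum_{v'\in\Sigma}\big|\{\theta'\in\R/\alpha_{v'}\Z:0<d(v',\theta')<\eta\}\big| .
\]
The function $d$ does not depend on $\eta$, so the right-hand side goes to $0$ with $\eta$. This is a contradiction.
\end{proof}

In the rest of this section, $Z$ is an admissible set for which every vertex is full or transparent. We fix $\ell>0$ such that $10\ell$ is smaller than $r_0$ and than all the radii $r_v$. For a regular point $w$ we set
\[
\Phi_w(t,y,\delta)=R^\delta\tau^y\phi^tw,\qquad t\in\R,\ |y|\leq2\ell .
\]
We think of $(t,y,\delta)$ as the unit vector of angle $\delta$ at the point $(t,y)$ of a plane strip.

A time $t_0$ is \emph{exceptional} if the segment $\{\tau^y\phi^{t_0}w,\ |y|\leq2\ell\}$ meets a vertex $v$, say for $y=y_0\neq0$. Then $\Phi_w$ is not defined on the vertical slit which starts from the tip $(t_0,y_0)$ and goes away from the axis $\{y=0\}$. On the rest of the rectangle $\{|t-t_0|<\ell,\ |y|\leq2\ell\}$, the point with polar coordinates $(r,\theta)$ about the tip is sent to the point $(r,\theta+\text{const})$ of $B(v,5\ell)$, where $\theta$ ranges over an open interval of length $2\pi$. In particular the exceptional times are $\ell$-separated. Off the slits, $\Phi_w$ is induced by a local isometry. We thus have the following rules for a non-vertical line of the strip.
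\begin{enumerate}[(a)]
\item A piece of line contained in $\Phi_w^{-1}(Z)$ remains in this set until it meets a slit.
\item If the corresponding vertex is transparent, it is still in this set beyond the slit.
\item If the vertex is full, every line through the tip lies in this set near the tip, on both sides.
\end{enumerate}

We say that $w$ is \emph{good} if it is regular, if $0$ is not an exceptional time, and if it has the following recurrence property. For any neighborhood $N$ of $w$ and any $\eta>0$ there exists $p_0>0$ such that, for $0<|p|\leq p_0$ and any interval $I\subset[-3\ell,3\ell]$ of length $\eta$,
\begin{equation}\label{rec}
\exists t\in\R,\qquad pt\in I\quad\text{and}\quad\phi^tw\in N .
\end{equation}

Consider a finite measure on $SM_0$ which is invariant under the flow and carried by the regular points, for instance the Liouville measure. Then almost every point is good. Indeed, by Birkhoff's theorem applied to a countable basis of open sets, almost every $w$ spends in each basic neighborhood a proportion of time which has a positive limit, both in the future and in the past. This gives \eqref{rec} for a fixed interval $I$, and finitely many intervals suffice. The condition on the time $0$ holds almost everywhere because exceptional times are isolated.

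\begin{lemma}\label{lem-cross}
Let $w$ be good. Assume that $\Phi_w(0,y_j,\delta_j)\in Z$ for a sequence such that $|y_j|\leq\ell$, $\delta_j\neq0$ and $\delta_j\to0$. Then $w\in Z$. If all the vertices are transparent, then $\tau^yw\in Z$ for $|y|\leq\ell$.
\end{lemma}

\begin{proof}
Let $p_j=\tan\delta_j$ and $\eta\in\,]0,\ell[$. Let $N$ be a neighborhood of $w$, so small that the times $t$ with $\phi^tw\in N$ are not exceptional.

We follow the line of slope $p_j$ from $(0,y_j)$, in the direction of time for which $|y|$ decreases (either direction if $y_j=0$). When we meet a slit, we go straight on if the vertex is transparent. Otherwise we start again from the tip with the same slope. By (a), (b) and (c) we stay in $\Phi_w^{-1}(Z)$. A restart does not increase $|y|$ and does not change the sign of $y$. So we reach the axis at a time $t_j$ with $|p_jt_j|\leq\ell$, and afterwards we have $|y|\leq\eta$ during a time $\eta/|p_j|$. For $j$ large, \eqref{rec} gives such a time $t$ with $\phi^tw\in N$. Hence $Z$ contains a point $R^{\delta_j}\tau^yw'$ with $w'\in N$ and $|y|\leq\eta$. Since $Z$ is closed and $N$, $\eta$ are arbitrary, we get $w\in Z$.

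If all the vertices are transparent, the line $t\mapsto y_j+p_jt$ lies in $\Phi_w^{-1}(Z)$ across the whole strip. Given $|y|\leq\ell$, we use \eqref{rec} to find $t$ with $\phi^tw\in N$ and $|y_j+p_jt-y|\leq\eta$, and we conclude in the same way.
\end{proof}

\begin{proposition}\label{prop-nofull}
Let $Z$ be admissible, with every vertex full or transparent. If $Z$ has no point over some non-empty open set $\omega$, then no vertex is full.
\end{proposition}

\begin{proof}
Let $B\subset M_0$ be a disc of radius $b\leq\ell/3$ such that the concentric disc of radius $4b$ is Euclidean. Let $\Theta_B$ be the set of directions $\theta$ for which $Z$ meets $B\times\{\theta\}$. If $x\in B$ and $(x,\theta)$ is good and not in $Z$, then by Lemma \ref{lem-cross} $\theta$ is not an accumulation point of $\Theta_B$.

For almost every $\theta$, the point $(x,\theta)$ is good for almost every $x\in B$. Moreover $Z$ is closed, and $\Theta_B$ has at most countably many isolated points. So for almost every $\theta\in\Theta_B$ the whole set $B\times\{\theta\}$ lies in $Z$. Therefore $|Z\cap S_xM_0|=|\Theta_B|$ for all $x\in B$.

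The function $x\mapsto|Z\cap S_xM_0|$ is thus locally constant on the connected set $M_0$. It vanishes on $\omega$, so $|\Theta_B|=0$ for all $B$. But if $B$ is close to a full vertex, then $\Theta_B$ contains an interval.
\end{proof}

\begin{proposition}\label{prop-nonper}
Assume that all the vertices are transparent. Let $w$ be good and not periodic. If $\tau^{y_0}w\in Z$ for some $|y_0|\leq\ell/2$, then $\tau^yw\in Z$ for all $|y|\leq\ell$.
\end{proposition}

\begin{proof}
By (a) and (b), the set $Y=\{y\in\,]-2\ell,2\ell[\;:\tau^y\phi^tw\in Z\}$ is the same for all non-exceptional $t$. It is relatively closed and contains $y_0$. Since $w$ is recurrent and not periodic, there are times $t_j$ such that $\phi^{t_j}w=\Phi_w(0,s_j,\delta_j)$, where $(s_j,\delta_j)\to(0,0)$ and $(s_j,\delta_j)\neq(0,0)$. They are not exceptional for $j$ large.

Assume that $\delta_j\neq0$ for infinitely many $j$. The points $\tau^{y_0}\phi^{t_j}w$ belong to $Z$, tend to $\tau^{y_0}w$ and make the angle $\delta_j$ with it. After moving them slightly along the flow, we can apply Lemma \ref{lem-cross}.

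Otherwise $\phi^{t_j}w=\tau^{s_j}w$ with $s_j\neq0$ for $j$ large. Then $y\in Y$ if and only if $y+s_j\in Y$, as long as both numbers are in $]-2\ell,2\ell[$. Since $s_j\to0$, the set $Y$ is the whole interval.
\end{proof}

\section{Estimate near a vertex}\label{sec-vertex}

In this section $h$ runs over a sequence going to $0$. We consider real-valued functions $u=u_h$ in the domain of $\Delta$ on a flat surface $M$, such that
\begin{equation}\label{quasi}
\nr u_{L^2(M)}=1\qquad\text{and}\qquad P_hu\text{ is negligible.}
\end{equation}

\begin{lemma}\label{lem-dir}
Let $v$ be the tip of a cone of angle $\alpha$ and $r_1>0$. There exists $C$ such that for $h$ small we can find $r(h)\in[r_1/2,r_1]$ for which $P_h$, with Dirichlet condition on $B(v,r(h))$, has an inverse of norm at most $Ch^{-2}$.
\end{lemma}

\begin{proof}
The Dirichlet eigenvalues of $B(v,r)$ are $\lambda_j/r^2$, where the $\lambda_j$ do not depend on $r$. By Weyl's law $O(h^{-2})$ of the $\lambda_j$ are smaller than $2r_1^2/h^2$. The number $r^2/h^2$ ranges over an interval of length $3r_1^2/(4h^2)$, so we can choose it at a distance from all the $\lambda_j$ which is bounded below independently of $h$.
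\end{proof}

This includes the case $\alpha=2\pi$. So near any point of $M$, $u$ differs by a negligible function from a real exact solution of $P_h\tilde u=0$.

We now recall the notion of microsupport. Let $g=g_h$ be bounded in $L^2$ on an open subset of $\R^2$, and let $\chi$ be a cut-off function equal to $1$ near $x_0$. We say that $(x_0,\xi_0)\notin\MS(g)$ if
\[
Tg(x,\xi)=\int e^{\frac ih(x-y)\cdot\xi-\frac1{2h}(x-y)^2}\chi(y)g(y)\,dy
\]
is negligible uniformly near $(x_0,\xi_0)$. This does not depend on $\chi$ and is invariant under Euclidean motions, so it makes sense on $M_0$. When $P_hg$ is negligible we have the following standard facts (see \cite{Sjo} and \cite[Chapters 3 and 4]{Mar}).
\begin{enumerate}[(M1)]
\item $\MS(g)$ is a closed subset of $\{|\xi|=1\}$, invariant under the geodesic flow.
\item $g$ is negligible near $x_0$ if and only if $\MS(g)$ has no point over $x_0$.
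\end{enumerate}
In (M2) large frequencies play no role, because an exact solution extends holomorphically to a fixed complex neighborhood of $x_0$ with a bound $e^{C/h}$.

Since $u$ is real, $Z=\MS(u)$ is admissible. The next proposition says that a vertex which does not diffract in some pair of opposite directions does not diffract at all.

\begin{proposition}\label{prop-vertex}
Assume that the directions $\theta_0$ and $\theta_0+\pi$ at the vertex $v$ are free for $\MS(u)$. Then there exist $r_v>0$ and solutions $U_v$ of $P_hU_v=0$ in the plane disc $B_{r_v}$, bounded in $L^2$, such that $U_v\circ\dev$ is $\alpha_v$-periodic in $\theta$ and $u-U_v\circ\dev$ is negligible on $B(v,r_v)$. In particular $v$ is transparent for $\MS(u)$.
\end{proposition}

\begin{proof}
{\bf 1.} Let $\alpha=\alpha_v$ and $\Lambda=\frac{2\pi}\alpha\Z$. By Lemma \ref{lem-dir} we may assume that $P_hu=0$ on $B(v,r_0/2)$. Since $u\in H^1$, we have there
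\begin{equation}\label{series}
u(r,\theta)=\sum_{\nu\in\Lambda}c_\nu J_{|\nu|}(r/h)e^{i\nu\theta},\qquad c_{-\nu}=\overline{c_\nu}.
\end{equation}
We set
\[
g(r,\theta)=\frac1{\sqrt{2\pi h}}\int_\R e^{-\frac{s^2}{2h}}u(r,\theta+s)\,ds=\sum_{\nu\in\Lambda}e^{-\frac{h\nu^2}2}c_\nu J_{|\nu|}(r/h)e^{i\nu\theta}.
\]
This is again an exact solution, bounded in $L^2$. Let $r_*=r_0/4$. By interior elliptic estimates, $g$ and $\partial_rg$ are $O(h^{-C})$ uniformly on the circle $\{r=r_*\}$.

\noindent{\bf 2.} Let $\theta_*$ be a free direction. We claim that $g$ and $\partial_rg$ are uniformly negligible near $x_*=(r_*,\theta_*)$. By (M2) and elliptic estimates, it is enough to check that $(x_*,\xi_*)\notin\MS(g)$ for all $\xi_*$.

We identify a sector around $\theta_*$ with a plane sector with apex at the origin, and we denote by $\mathcal R_s$ the rotation of angle $s$. For any small $s_0>0$ we have near $(x_*,\xi_*)$, up to a negligible term,
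\[
Tg(x,\xi)=\frac1{\sqrt{2\pi h}}\int_{-s_0}^{s_0}e^{-\frac{s^2}{2h}}\,Tu(\mathcal R_sx,\mathcal R_s\xi)\,ds .
\]
If $\xi_*$ is parallel to $x_*$, then $(x_*,\xi_*)\notin\MS(u)$, and this is negligible for $s_0$ small. Otherwise $x_*\cdot\xi_*^\perp\neq0$. The integrand is an entire function of $s$. For $s$ real and $\lambda$ small, using $\mathcal R_{i\lambda}\xi=\xi\cosh\lambda+i\xi^\perp\sinh\lambda$ and maximizing the real part of the exponent with respect to $y$, we get
\[
\big|Tu(\mathcal R_{s+i\lambda}x,\mathcal R_{s+i\lambda}\xi)\big|\leq C\exp\Big(\frac{\lambda\,x\cdot\xi^\perp+C\lambda^2}h\Big).
\]
We push the segment of integration to $\Im s=\lambda$, where $\lambda\,x_*\cdot\xi_*^\perp<0$ and $|\lambda|$ is small. The new segment gives a negligible contribution by this bound, and the two vertical sides do so thanks to the Gaussian factor. The claim is proved.

\noindent{\bf 3.} We now pass to the far field. The function $\mathcal H(\nu,x)=e^{i\pi\nu/2}H^{(1)}_\nu(x)$ is even in $\nu$, and Sommerfeld's formula \cite[\S6.21]{Wat} reads
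\[
\mathcal H(\nu,x)=\frac1\pi\int_\Gamma e^{ix\cos t+i\nu t}\,dt,\qquad x>0 .
\]
Here $\Gamma$ is the path $t(s)=2\arcsin(e^{-i\pi/4}s/\sqrt2)$, $s\in\R$, on which $\cos t=1+is^2$, $|t|\leq C|s|$ and $|t'|\leq C$. For $\sigma>0$ small we set
\[
K(r,\theta)=\frac1{2\pi}\int_\R e^{-\frac{h\nu^2}{2\sigma}}\mathcal H(\nu,r/h)e^{i\nu\theta}\,d\nu
=\frac1\pi\sqrt{\frac\sigma{2\pi h}}\int_\Gamma e^{\frac{ir\cos t}h-\frac{\sigma(t+\theta)^2}{2h}}\,dt .
\]
We have $|e^{ir\cos t/h}|=e^{-rs^2/h}$ and $\Re\big((t+\theta)^2\big)\geq\theta^2/2-3|t|^2$. So we can fix $\sigma$, depending only on $r_*$, such that
\begin{equation}\label{kernel}
|K(r_*,\theta)|+|\partial_rK(r_*,\theta)|\leq Ch^{-2}e^{-\frac{\sigma\theta^2}{4h}},\qquad\theta\in\R .
\end{equation}
Let $G=\frac{\pi r_*}{2i}\big(\partial_rK*g-K*\partial_rg\big)\big|_{r=r_*}$, where the convolution is in $\theta\in\R$. The Wronskian of $J_\nu$ and $H_\nu^{(1)}$ is $2i/(\pi x)$, so
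\[
G(\theta)=\sum_{\nu\in\Lambda}a_\nu e^{i\pi|\nu|/2}e^{i\nu\theta},\qquad a_\nu=e^{-\frac{h\nu^2}2(1+\frac1\sigma)}c_\nu .
\]
By \eqref{kernel} and the first two steps, $G$ is uniformly $O(h^{-C})$, and it is uniformly negligible near $\theta_0$ and near $\theta_0+\pi$.

\noindent{\bf 4.} Consider $D(\theta)=G(\theta)-\overline{G(\theta+\pi)}$. Since $a_{-\nu}=\overline{a_\nu}$, the terms with $\nu\geq0$ cancel:
\[
D(\theta)=\sum_{\nu\in\Lambda}a_\nu\Big(e^{i\pi|\nu|/2}-e^{-i\pi|\nu|/2+i\pi\nu}\Big)e^{i\nu\theta}
=2i\sum_{\nu<0}a_\nu e^{-i\pi|\nu|/2}\sin(\pi|\nu|)e^{i\nu\theta}.
\]
Thus $D$ extends to a holomorphic function of $\zeta=e^{-2i\pi\theta/\alpha}$ in the unit disc. It is $O(h^{-C})$, and negligible on a fixed arc of the unit circle. By subharmonicity of $\ln|D|$, it is $O(e^{-c/h})$ on $\{|\zeta|=1/2\}$. Cauchy's inequalities give $|a_\nu\sin\pi\nu|\leq Ce^{-c/h}2^{\alpha|\nu|/2\pi}$ for $\nu<0$, and hence for all $\nu$. So there exists $\eta\in\,]0,r_*]$ such that
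\begin{equation}\label{coeff}
\sup_{|\nu|\leq\eta/h}|c_\nu\sin\pi\nu|\quad\text{is negligible.}
\end{equation}
By Lemma \ref{lem-J} and orthogonality, the sum of the terms with $|\nu|>\eta/h$ in \eqref{series} is negligible on $B(v,\eta/2)$. We also recall that $|J_{|\nu|}|\leq1$.

\noindent{\bf 5.} If $\alpha/2\pi$ is rational, then $|\sin\pi\nu|$ is bounded below on $\Lambda\setminus\Z$. By \eqref{coeff} we can take for $U_v$ the sum of the terms of \eqref{series} with $\nu\in\Lambda\cap\Z$ and $|\nu|\leq\eta/h$, and $r_v=\eta/2$.

Assume that $\alpha/2\pi$ is irrational. Since $|e^{2i\pi\nu}-1|=2|\sin\pi\nu|$, the difference $u(r,\theta+2\pi)-u(r,\theta)$ is negligible on $B(v,\eta/2)$. Over this ball, $\MS(u)$ is therefore invariant under the rotation of angle $2\pi$ about $v$. Being closed, it is invariant under all the rotations about $v$. As $\theta_0$ is free, there exists $\eta'\in\,]0,\eta/4[$ such that no unit vector over $\{r=\eta/4\}$ with angular momentum in $]-\eta',\eta'[$ belongs to $\MS(u)$. By (M1), $\MS(u)$ has no point over $\{0<r<\eta'\}$.

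Let $\chi$ be a radial cut-off function supported in $B(v,\eta')$ and equal to $1$ on $B(v,\eta'/2)$. By (M2) and elliptic estimates, $P_h(\chi u)$ is negligible. Then so is $\chi u$ by Lemma \ref{lem-dir}, and we can take $U_v=0$ and $r_v=\eta'/2$.

In both cases $\MS(u)$ is near $v$ the inverse image of $\MS(U_v)$, which is a union of chords by (M1).
\end{proof}

\begin{corollary}\label{cor-all}
If $u$ is moreover negligible on a non-empty open set $\omega$, then the conclusion of Proposition \ref{prop-vertex} holds at every vertex.
\end{corollary}

\begin{proof}
By Propositions \ref{prop-pencil} and \ref{prop-vertex}, it holds at every vertex which is not full for $\MS(u)$. So each vertex is full or transparent. Since $\MS(u)$ has no point over $\omega$, Proposition \ref{prop-nofull} shows that no vertex is full.
\end{proof}

\section{Semiclassical measure and unique continuation}\label{sec-measure}

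We now prove Theorem \ref{th-uc}. It is enough to consider flat surfaces. Indeed, given a bounded polygonal domain $\Omega$, we identify in $\overline\Omega\times\{\pm1\}^2$ the point $(x,a,b)$ with $(x,-a,b)$ when $x$ is on a Dirichlet side, and with $(x,a,-b)$ when $x$ is on a Neumann side. Each connected component of the quotient is a flat surface, oriented by the sign of $ab$. If $u$ is in the domain of $\Delta$ on $\Omega$, then $(x,a,b)\mapsto au(x)$ is in the domain of $\Delta$ on this surface, and its Laplacian is $a\Delta u(x)$.

Assume that the theorem fails on a flat surface $M$ for some $\omega$ and $\e$. Taking real or imaginary parts and normalizing, we get a sequence of real functions $u$ which satisfies \eqref{quasi} and is negligible on $\omega$. Let $U_v$, $v\in\Sigma$, be given by Corollary \ref{cor-all}.

After extracting a subsequence, $u$ has a semiclassical measure $\mu$ over $M_0$ and each $U_v$ has a semiclassical measure $\mu_v$ over $B_{r_v}$. These measures are finite, carried by the unit vectors and locally invariant under the flow (see \cite[Chapter 5]{Zwo}). Since $h\nabla u$ and $h\nabla U_v$ are locally bounded in $L^2$, their projections are the weak limits of $|u|^2dx$ and $|U_v|^2dx$. Near $v$, the measure $\mu$ is the pull-back of $\mu_v$ by $\dev$. Hence
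\[
S=\supp\mu
\]
is an admissible set for which all the vertices are transparent, and it has no point over $\omega$. We use the notation of Section \ref{sec-dyn} for this set.

\begin{proposition}\label{prop-nonzero}
We have $\mu\neq0$.
\end{proposition}

\begin{proof}
If $\mu=0$, then each $\mu_v$ is carried by the fiber over the origin, so it vanishes by invariance. Then $u$ goes to $0$ in $L^2$ near every point of $M$, including the vertices. This contradicts \eqref{quasi}.
\end{proof}

To prove that $\mu=0$ we need the analog of Proposition \ref{prop-nonper} for periodic points. It relies on a one-dimensional estimate.

\begin{lemma}\label{lem-ode}
Let $I$ and $I'$ be non-empty open intervals whose closures lie in a bounded open interval $J$, and let $\eta>0$. There exists $C$ such that for all $\lambda\in\R$ and $\varphi\in H^2(J)$,
\[
\nr\varphi_{L^2(I')}^2\leq\eta\nr\varphi_{L^2(J)}^2+C\nr\varphi_{L^2(I)}^2+C\nr{\varphi''+\lambda\varphi}_{L^2(J)}^2 .
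\]
\end{lemma}

\begin{proof}
Let $F=\varphi''+\lambda\varphi$, and let $\psi\in C_0^\infty(J,[0,1])$ be equal to $1$ on $I'$. Multiplying by $\psi^2\overline\varphi$ and integrating, we get $-\lambda\nr{\psi\varphi}^2\leq\nr{\psi'\varphi}^2+\nr F\nr\varphi$. This proves the estimate for $\lambda\leq-\lambda_0$, if $\lambda_0$ is large.

For $\lambda\geq-\lambda_0$ the kernel $\sin(\sqrt\lambda\,y)/\sqrt\lambda$ is uniformly bounded on bounded sets, so by Duhamel's formula we may assume that $F=0$. On the two-dimensional space of solutions, the norms of $L^2(I)$ and $L^2(J)$ are equivalent uniformly in $\lambda$. This follows from compactness for bounded $\lambda$, and from the almost orthogonality of $e^{\pm i\sqrt\lambda y}$ for large $\lambda$.
\end{proof}

\begin{proposition}\label{prop-per}
Let $w$ be good and periodic. If $\tau^{y_0}w\in S$ for some $|y_0|\leq\ell/2$, then $\tau^yw\in S$ for all $|y|\leq\ell$.
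\end{proposition}

\begin{proof}
Let $L$ be the period and $\T=\R/L\Z$. Let $U_0(t,y)$ be the value of $u$ at the base point of $\tau^y\phi^tw$. It is defined on $\T\times\,]-2\ell,2\ell[$ outside finitely many slits.

Around an exceptional time $t_0$, on the rectangle $\{|t-t_0|<\ell\}$, the function $U_0$ differs by a negligible function from an exact solution $U_{t_0}$, obtained from some $U_v$ by a Euclidean motion. There we replace $U_0$ by $(1-\beta)U_0+\beta U_{t_0}$, where $\beta(t)$ is equal to $1$ near $t_0$ and supported in $\{|t-t_0|<\ell/2\}$. Near the support of $\beta'$, both $U_0-U_{t_0}$ and $P_h(U_0-U_{t_0})$ are negligible, and then so is the gradient of $U_0-U_{t_0}$ on compact subsets.

We obtain a function $U$ on $\T\times J$, where $J=\,]-3\ell/2,3\ell/2[$, which is bounded in $L^2$ and such that $P_hU$ is negligible. Its semiclassical measure $\tilde\mu$, written in the variables $(t,y,\delta)$, is invariant under the flow of the flat cylinder. Off the slits it is the pull-back of $\mu$ by $\Phi_w$.

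Assume that $\tau^{y_1}w\notin S$ for some $|y_1|\leq\ell$. Then the circle $\{y=y_1,\ \delta=0\}$ does not meet $\supp\tilde\mu$. By compactness there are an open interval $I\ni y_1$ and $\delta_0\in\,]0,\pi/2[$ such that $\supp\tilde\mu$ does not meet $\{y\in\overline I,\ |\delta|\leq\delta_0\}$. Let $\chi\in C_0^\infty(]\cos\delta_0,+\infty[)$ be real with $\chi(1)=1$, and let $W=\chi(hD_t)U$. For real $\psi\in C_0^\infty(J)$ we have
\begin{equation}\label{limW}
\nr{\psi(y)W}^2_{L^2}\xrightarrow[h\to0]{}\int\psi(y)^2\chi(\cos\delta)^2\,d\tilde\mu .
\end{equation}
So $W$ goes to $0$ in $L^2(\T\times I)$.

We expand $W$ in Fourier series in $t$. To the coefficient of index $n$ we apply Lemma \ref{lem-ode} with $I'=\,]-\ell,\ell[$ and $\lambda=h^{-2}-(2\pi n/L)^2$, and we sum over $n$. For any $\eta>0$ this gives
\[
\nr W^2_{L^2(\T\times I')}\leq\eta\nr W^2_{L^2(\T\times J)}+C\nr W^2_{L^2(\T\times I)}+Ch^{-4}\nr{\chi(hD_t)P_hU}^2_{L^2(\T\times J)} .
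\]
Hence $W$ goes to $0$ in $L^2(\T\times I')$. By \eqref{limW}, $\tilde\mu$ vanishes near $(0,y_0,0)$, so $\tau^{y_0}w\notin S$.
\end{proof}

\begin{proposition}\label{prop-zero}
We have $\mu=0$.
\end{proposition}

\begin{proof}
A priori $\mu$ could charge trajectories which end at a vertex, so we first average it. For $|y|\leq\ell/2$, the map $\tau^y$ is defined except at some vectors tangent to the circles centered at the vertices. These vectors lie in a hypersurface transverse to the flow, which is $\mu$-null. So we can set
\[
\mu'=\int_{-\ell/2}^{\ell/2}(\tau^y)_*\mu\,dy .
\]
Near a vertex $v$, $\mu'$ is the pull-back by $\dev$ of the same average of $\mu_v$. The latter is invariant under the flow, and by Fubini's theorem it gives no mass to the lines through the origin. Away from the vertices, $\tau^y$ commutes with the flow. Thus $\mu'$ is a finite invariant measure carried by the regular points, and $\mu'$-almost every point is good.

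For $\mu$-almost every $w\in S$ there is therefore some $|y_0|\leq\ell/2$ such that $\tau^{-y_0}w$ is good. By Propositions \ref{prop-nonper} and \ref{prop-per} we have $\tau^yw\in S$ for $|y|\leq\ell/2$. Such points $w$ are dense in $S$, so for any $w\in S$ we have $\tau^yw\in S$ for all small $y$.

Since $S$ is also invariant under $\phi^t$, its projection on $M_0$ is open. This projection is closed because the fibers are compact, and it does not meet $\omega$. As $M_0$ is connected, $S$ is empty.
\end{proof}

Propositions \ref{prop-nonzero} and \ref{prop-zero} contradict each other, and Theorem \ref{th-uc} is proved.

\section{Resolvent estimates}\label{sec-res}

To apply Theorem \ref{th-uc} in an unbounded domain, we estimate the solution on a large annulus by its outgoing flux. As in \cite{Bur98}, this is done by separation of variables.

\begin{proof}[Proof of Theorem \ref{th-res}]
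{\bf 1.} Let $k=\sqrt E/h$, let $u$ be an outgoing solution and $X=\nr u_{L^2(\Omega\cap B_{4R})}$. For $r>R$ we have
\[
u=\sum_{n\in\Z}u_nH^{(1)}_{|n|}(kr)e^{in\theta}.
\]
We multiply \eqref{helmholtz} by $\overline u$, integrate over $\Omega\cap B_{2R}$ and take the imaginary part. This gives
\[
4h^2\sum_{n\in\Z}|u_n|^2+h\int_\Omega V_2|u|^2=-\Im\int_\Omega f\,\overline u .
\]
Let $V_2^+$ be the positive part of $V_2$. Since $V_2\geq V_2^+-e^{-\e/h}$ and $V_2^2\leq mV_2^++e^{-2\e/h}$, and since $V_2$ vanishes outside $B_R$, we get
\begin{equation}\label{flux}
\sum_{n\in\Z}|u_n|^2+\nr{V_2u}^2\leq Ch^{-2}\big(\nr fX+e^{-\e/h}X^2\big).
\end{equation}
Let $A=\{3R<|x|<6R\}$. We treat separately the modes $|n|\leq2kR$ and $|n|>2kR$. By Lemma \ref{lem-H} there is $c>0$ such that
\begin{equation}\label{annulus}
\nr u^2_{L^2(A)}\leq C\sum_{n\in\Z}|u_n|^2+Ce^{-c/h}X^2 .
\end{equation}

\noindent{\bf 2.} Let $\chi\in C_0^\infty(B_{5R})$ be equal to $1$ on $B_{4R}$, and let $Q$ be an open square containing $B_{6R}$. Then $\Omega\cap Q$ is a bounded polygonal domain, on which we put the Dirichlet condition along $\partial Q$. The function $\chi u$ vanishes on $\omega=\{5R<|x|<6R\}$. Let $\eta=\min(\e,c)/4$. For $h$ small, Theorem \ref{th-uc} with semiclassical parameter $1/k$ and interior elliptic estimates on $A$ give
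\[
X\leq e^{\eta/h}\nr{(-h^2\Delta-E)(\chi u)}\leq Ce^{\eta/h}\Big(\nr f+\nr{V_2u}+\nr u_{L^2(A)}\Big).
\]
With \eqref{flux} and \eqref{annulus} we obtain
\[
X^2\leq Ch^{-2}e^{2\eta/h}\Big(\nr f^2+\nr fX+e^{-4\eta/h}X^2\Big).
\]
For $h$ small the last term is absorbed by the left-hand side, and
\[
X\leq Ch^{-2}e^{2\eta/h}\nr f\leq e^{\e/h}\nr f .
\]
This proves the estimate and uniqueness. Existence follows from the Fredholm alternative, applied to the problem on $\Omega\cap B_{2R}$ with the outgoing Dirichlet-to-Neumann condition on the circle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-res}]
Let $\partial\Omega\subset B_R$, and let $R_0(\kappa)$ be the continuation of the free resolvent $(-\Delta-\kappa^2)^{-1}$ on $\R^2$. Let $\chi_0,\chi\in C_0^\infty(B_R)$ be such that $\chi_0=1$ near $\R^2\setminus\Omega$ and $\chi=1$ near $\supp\chi_0$. Let $\kappa=k-i\gamma$ be a resonance with $0\leq\gamma\leq e^{-\e k}$. There is a resonant state $\varphi$, which satisfies the boundary conditions and
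\[
(\Delta+\kappa^2)\varphi=0,\qquad(1-\chi)\varphi=R_0(\kappa)g,\qquad g=[\Delta,\chi]\varphi .
\]
We normalize it in $L^2(\Omega\cap B_R)$, so that $\nr g=O(k)$.

The operator $R_0(\cdot):L^2(B_R)\to H^2(B_R)$ is holomorphic and polynomially bounded at distance less than $1$ from $k$. So $R_0(k)-R_0(\kappa)$ is $O(\gamma k^C)$ between these spaces. The function
\[
u=\varphi+(1-\chi_0)\big(R_0(k)-R_0(\kappa)\big)g
\]
equals $R_0(k)g$ outside $B_R$, so it is outgoing. For $k$ large its norm on $\Omega\cap B_R$ is at least $1/2$, while $(\Delta+k^2)u$ vanishes outside $B_R$ and is $O(\gamma k^C)$. This contradicts Theorem \ref{th-res} applied with $h=1/k$, $E=1$, $V_2=0$ and $\e/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-bounded}]
The first statement is Theorem \ref{th-uc} with $h=1/\lambda$.

For the second, let $s\in\R$ and $(-\Delta-s^2+isa)u=f$. Taking the imaginary part of the scalar product with $u$, we get $|s|\int a|u|^2\leq\nr f\nr u$. For any $\e>0$ and $|s|$ large, Theorem \ref{th-uc} then gives
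\[
\nr u^2\leq Ce^{2\e|s|}\big(\nr f^2+\nr f\nr u\big).
\]
Hence $\nr u\leq e^{o(|s|)}\nr f$.

The generator $\mathcal A$ of the damped wave semigroup on $H_0^1(\Omega)\times L^2(\Omega)$ has compact resolvent. It has no imaginary eigenvalue, since $\Delta$ is invertible and its eigenfunctions are analytic in $\Omega$. Its resolvent at $is$ is estimated by the inverse of $-\Delta-s^2+isa$ up to polynomial factors, so
\[
\mathcal M(s)=\sup_{|s'|\leq s}\nr{(is'-\mathcal A)^{-1}}\leq e^{o(s)} .
\]
By \cite[Theorem 1.5]{BD}, for a bounded semigroup with no spectrum on $i\R$ we have $\nr{e^{t\mathcal A}\mathcal A^{-1}}\leq C/\mathcal M_{\log}^{-1}(t/C)$ for large $t$, where
\[
\mathcal M_{\log}(s)=\mathcal M(s)\big(\ln(1+\mathcal M(s))+\ln(1+s)\big).
\]
Here $\mathcal M_{\log}(s)\leq e^{o(s)}$, so $\mathcal M_{\log}^{-1}(t/C)/\ln t$ goes to $+\infty$.
\end{proof}

\appendix

\section{Two estimates for Bessel functions}

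\begin{lemma}\label{lem-J}
For $0<x\leq\nu/2$ we have $0<J_\nu(x)\leq(2/3)^{\nu/2}J_\nu(3x/2)$.
\end{lemma}

\begin{proof}
As long as $J_\nu>0$, the function $q=xJ_\nu'/J_\nu$ satisfies $xq'=\nu^2-x^2-q^2$, and $q(0)=\nu$. At a first point $x\leq3\nu/4$ where $q=\nu/2$ we would have $q'>0$, which is impossible. So $q>\nu/2$ on $]0,3\nu/4]$, and $x^{-\nu/2}J_\nu(x)$ is positive and increasing there.
\end{proof}

\begin{lemma}\label{lem-H}
Let $R>0$. There exist $C,c>0$ such that the following holds for $k\geq1$, $r\geq3R$ and any integer $n\geq0$.
\begin{enumerate}[(i)]
\item If $n\leq2kR$, then $|H_n^{(1)}(kr)|\leq C$.
\item If $n>2kR$, then $|H_n^{(1)}(kr)|\leq Ce^{-ck}|H_n^{(1)}(ks)|$ for all $s\in[R,5R/4]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[\S13.74]{Wat}, $|H_n^{(1)}|$ is decreasing on $]0,+\infty[$, and $|H_n^{(1)}(x)|^2\leq\frac2\pi(x^2-n^2)^{-1/2}$ for $x>n$. This gives (i).

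The function $y(s)=|H_n^{(1)}(ks)|$ is the modulus of a non-vanishing solution of Bessel's equation, so $y''+y'/s\geq(n^2/s^2-k^2)y$. If $n>2kR$, using $y'\leq0$ we get $y''\geq\frac79k^2y$ on $[R,3R/2]$. On this interval we thus have
\[
y(s)\geq y(3R/2)\cosh\Big(\frac{\sqrt7}3\,k\,(3R/2-s)\Big).
\]
Since $y(3R/2)\geq y(r)$, this gives (ii).
\end{proof}

\end{document}
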